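\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[2]{\medskip\noindent$\bullet$ \textsc{Step #1.} \textit{#2.}}

\begin{document}

\title{\bf Unconditional Uniqueness and a Wiener-Type Existence Test\\ for the One-Phase Muskat Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a Widder theory for the one-phase Muskat equation $\partial_tf+G(f)f=0$ in $\RR^N$, $N\ge1$, a quasilinear version of the fractional heat equation $\partial_tf+(-\Delta)^{1/2}f=0$. Every weak solution has an initial trace and is determined by it. For this the interface need only be measurable, with no restriction on its sign or its growth. For data bounded on one side we find the necessary and sufficient condition for existence: it is the convergence of a series of Wiener type over dyadic cubes, and the solution is then global. The same test is sufficient for data of two signs. It is not a growth condition, although on Lipschitz data it reduces to the integral condition of the linear theory.
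\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper treats the Cauchy problem, in the whole space and with arbitrary data, for the nonlinear and nonlocal parabolic equation
\begin{equation}\label{M}
\partial_tf+G(f)f=0,\qquad x\in\RR^N,\quad t>0,
\end{equation}
known as the one-phase Muskat problem, or the Hele-Shaw problem with gravity. A fluid fills the region $\{y<f(t,x)\}$ of a porous medium and is at rest at great depth. It moves with the divergence-free velocity $-\nabla(P+y)$, and its pressure $P\ge0$ vanishes on the free surface. The operator $G(f)$ is the Dirichlet-to-Neumann map of the fluid region. Since $G(0)=(-\Delta)^{1/2}$, the linearization of \eqref{M} at rest is the case $s=1/2$ of the fractional heat equation $\partial_tu+(-\Delta)^su=0$.

For the linear equation, Bonforte, Sire and V\'azquez \cite{BSV}, continuing \cite{BPSV}, proved that nonnegative solutions correspond one to one to the nonnegative measures that integrate $(1+|x|)^{-N-2s}$. We answer the same three questions for \eqref{M}: which data produce a solution, whether every solution has a datum, and whether the datum determines the solution.

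Let $f_0:\RR^N\to[-\infty,+\infty]$ be measurable. For a dyadic cube $Q\subset\RR^N$ with center $x_Q$ and side $\ell\in\{1,2,4,\dots\}$, put
\begin{equation}\label{mu}
\begin{gathered}
\omega(Q)=\Big(\frac{\ell}{\ell+|x_Q|}\Big)^{N+1},\qquad E^\pm(Q)=\{x\in Q:\ f_0(x)<\pm\ell\},\\
\mu^\pm(Q)=\inf_{0\ne\eta\in H^1(Q)}\frac{\ell^2\int_Q|\nabla\eta|^2+\ell\int_{E^\pm(Q)}\eta^2}{\int_Q\eta^2}\,.
\end{gathered}
\end{equation}
The Neumann eigenvalue $\mu^\pm(Q)$ measures how well the dry region absorbs fluid at height $\pm\ell$ over $Q$. It depends on both the capacity and the volume of that region. We say that $f_0$ belongs to the class $\cA$ if
\begin{align}
\sum_{Q:\ \mu^+(Q)<a}\omega(Q)&<\infty\qquad\text{for some }a>0,\label{A+}\\
\sum_{Q}\min\{1,\mu^-(Q)\}\,\omega(Q)&<\infty.\label{A-}
\end{align}
The first condition is automatic when $f_0\le0$, and the second when $f_0\ge0$. We prove that each $f_0\in\cA$ generates a global solution, and that a datum of one sign outside $\cA$ generates none, on any time interval.

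The outcome differs from the linear theory in three ways. First, initial traces are always functions, never singular measures. Second, traces and uniqueness need no condition on the sign or size of $f$. In \cite{BSV}, weighted integrability is part of the notion of solution and the trace problem for signed solutions is left open. Third, $\cA$ is not a growth class. It contains data of arbitrarily fast growth, and it excludes some data that are admissible for the linear equation. For instance, when $N=1$ and $\beta>0$, the datum
\begin{equation}\label{example}
f_0(x)=(1+x^2)^{\beta/2}\sin^2x
\end{equation}
has a solution exactly when $\beta<3$, while the linear threshold is $\beta<1$.

Theories of this kind go back to Widder \cite{W} for the heat equation. For the porous medium equation they are due to Aronson and Caffarelli \cite{AC}, B\'enilan, Crandall and Pierre \cite{BCP}, and Dahlberg and Kenig \cite{DK}. See \cite{GMP} for the fractional porous medium equation with finite measures.

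Equation \eqref{M} has been much studied in recent years. Local well-posedness in subcritical Sobolev spaces is proved in \cite{AMS,NP}. Dong, Gancedo and Nguyen \cite{DGN,DGN3} obtained global well-posedness for periodic Lipschitz data when $N=1,2$. Schwab, Tu and Turanova \cite{STT} treated bounded uniformly continuous data in all dimensions. The closest precedent is the work of Alazard and Koch \cite{AK}, who construct a semi-flow for rough interfaces, not necessarily graphs, that lie between two horizontal planes. The data in all these papers are bounded. Hele-Shaw flows without gravity that start from entire Lipschitz graphs are studied in \cite{CJK}, and some unbounded solutions of the two-phase problem in \cite{Sa}.

We take from \cite{AK} the use of free-falling coordinates and of the Baiocchi--Duvaut transform, which leads to an obstacle problem; for bounded fluid domains see \cite{EJ,Gu}. Our work concerns the behavior of that problem at infinity, and it has two main ingredients. One is a weighted energy estimate, which we close by a continuity argument that starts at infinite depth. The other is a Phragm\'en--Lindel\"of principle valid in every subgraph. It replaces the boundary Harnack inequality, which is not available in such domains. The form of our two series comes from the tests for minimal thinness of Lelong-Ferrand, Beurling, Maz'ya and Dahlberg, see \cite{AE,Da}. Local eigenvalues like \eqref{mu} are familiar from Molchanov's discreteness criterion, see \cite{MS}.

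\medskip
\noindent\textsc{Organization.} Solutions are understood in the sense of Definition \ref{def}. There are four main results.
\begin{itemize}
\item Existence, Theorem \ref{thm.exist}: each $f_0\in\cA$ has a global solution, given by a representation formula.
\item Initial traces, Theorem \ref{thm.trace}: each solution has an initial datum.
\item Uniqueness, Theorem \ref{thm.uniq}: solutions with ordered data are ordered.
\item Optimality, Theorem \ref{thm.opt}: solutions of one sign correspond one to one to the data of that sign in $\cA$.
\end{itemize}
Section \ref{sec.explicit} gives explicit forms of the test. Section \ref{sec.comments} discusses the hypotheses and what remains open.

\medskip
\noindent\textsc{Notations.} We write $d=N+1$, $X=(x,y)\in\RR^N\times\RR$, $e=(0,1)$ and $y^\pm=\max\{\pm y,0\}$. Balls $B_r(X)$ are taken in $\RR^d$, and $B_r=B_r(0)$. The weights are
\[
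\Phi(x)=(1+|x|)^{-d},\qquad\Psi_R(X)=(R+|X|)^{-d},\qquad\Psi=\Psi_1,
\]
and $L^1_\Phi=L^1(\RR^N,\Phi\,dx)$ is the space of \cite{BSV} for $s=1/2$. A cube $Q$ is always dyadic, with side $\ell\ge1$. The symbol $\asymp$ means that a ratio lies between two positive constants.

\section{Preliminaries and notion of solution}

\noindent$\bullet$ \textbf{Weak formulation.} Extend the pressure by zero and pass to coordinates that fall with unit speed:
\[
p(t,x,y)=P(t,x,y-t),\qquad\sigma(t,x,y)=\one_{\{y>f(t,x)+t\}}.
\]
Thus $\sigma$ is the indicator of the dry region. In these coordinates a smooth interface advances with normal velocity $|\nabla p|$, and $\Delta p$ is $|\nabla p|$ times surface measure. The equations of motion therefore read
\begin{equation}\label{weak}
\partial_t\sigma+\Delta p=0,\qquad p\ge0,\qquad p\,\sigma=0.
\end{equation}
The state of rest is $f=0$, $p=(t-y)^+$.

To state the condition at great depth, fix $\gamma\in(0,1/2]$. For $v\in L^1_\loc(\RR^d)$ we write
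\[
v\sim\alpha|y|\qquad\text{if}\qquad R^{-1}v(R\,\cdot)\to\alpha|y|\ \text{ in }L^1(B_\gamma(-e))\text{ as }R\to\infty.
\]
This involves $v$ only in a cone around the downward vertical, as thin as we like. When two solutions are compared we use the smaller of their values of $\gamma$.

\begin{defn}\label{def}
A measurable function $f:(0,T)\times\RR^N\to[-\infty,+\infty]$ is a \emph{weak solution} of \eqref{M} if there is $p\in L^1_\loc((0,T);H^1_\loc(\RR^d))$ such that
\begin{enumerate}
\item[(i)] \eqref{weak} holds, the equation in distributions and the other two conditions a.e.;
\item[(ii)] $p(t)\sim|y|$ for a.e.\ $t\in(0,T)$.
\end{enumerate}
It has \emph{initial datum} $f_0$ if $\sigma(t)\to\sigma_0:=\one_{\{y>f_0(x)\}}$ in $L^1_\loc(\RR^d)$ as $t\to0$ outside a null set.
\end{defn}

Classical solutions with $P+y$ bounded are weak solutions. The class of weak solutions is invariant under horizontal and vertical translations, after decreasing $\gamma$.

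\medskip
\noindent$\bullet$ \textbf{Classical facts.} We use the following, see \cite{AG,GT,KS}.

\smallskip
(F1) If $\Delta w$ is bounded, then $w\in W^{2,q}_\loc$ for all $q<\infty$, and $\Delta w=0$ a.e.\ on $\{w=0\}$. If $w\ge0$ and $0\le\Delta w\le1$ in $\RR^d$, then $w(X)\le C(w(0)+|X|^2)$ by Harnack's inequality.

\smallskip
(F2) Let $w\ge0$ be continuous in $\{y\le0\}$ and harmonic in $\{y<0\}$, and let $b=w(\cdot,0)$. Then $b\in L^1_\Phi$ and, for some $\alpha\ge0$,
\begin{equation}\label{poisson}
w(x,y)=\alpha|y|+c_N\int_{\RR^N}\frac{|y|\,b(\xi)}{(|x-\xi|^2+y^2)^{d/2}}\,d\xi,\qquad y<0.
\end{equation}
In particular $w\ge\alpha|y|$ there, and $w\sim\alpha|y|$ by dominated convergence.

\smallskip
(F3) In a bounded cylinder, with nonnegative Lipschitz boundary values, the obstacle problem
\begin{equation}\label{obst}
\Delta w=\sigma_0\one_{\{w>0\}},\qquad w\ge0,
\end{equation}
has a solution that is continuous up to the boundary. If $v\ge0$ is continuous, $\Delta v\le\sigma_0$ in a subdomain and $v\ge w$ on its boundary, then $v\ge w$ inside, because $w-v$ is subharmonic on $\{w>v\}$.

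\medskip
\noindent$\bullet$ \textbf{Counting cubes.} The sum of $\omega(Q)$ over the cubes of a given side is finite. Moreover, if $g\ge0$ is measurable and $c,\theta>0$, then
\begin{equation}\label{count}
\sum\big\{\omega(Q):\ |Q\cap\{g\ge c\ell\}|\ge\theta|Q|\big\}\le C(N,c,\theta)\int_{\RR^N}g\,\Phi\,dx .
\end{equation}
Indeed, each term is at most $C\ell\int_{Q\cap\{g\ge c\ell\}}\Phi$, and the sides of the cubes containing $x$ with $c\ell\le g(x)$ add up to at most $2g(x)/c$.

\section{Existence for admissible data. Representation formula}

For $t\ge0$, let $w_n(t)$ be the solution of \eqref{obst} in $Z_n=\{|x|<n,\ |y|<n\}$ with boundary values $ty^-$.

\begin{thm}[Existence for data in $\cA$]\label{thm.exist}
Let $f_0\in\cA$. Then a subsequence of $w_n$ converges locally uniformly in $[0,\infty)\times\RR^d$ to a function $w$, and
\begin{equation}\label{repr}
f(t,x)=\max\big\{f_0(x),\ \sup\{y:\ w(t,x,y)>0\}\big\}-t,\qquad p=\partial_tw,
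\end{equation}
is a weak solution on $(0,\infty)$ with initial datum $f_0$. If $f_0$ is finite a.e., so is $f(t)$.
\end{thm}

Theorem \ref{thm.uniq} will show that the whole sequence converges. The proof needs two lemmas. The first uses only the equation, and the second only condition \eqref{A+}.

\begin{lem}[Weighted energy estimate]\label{lem.energy}
Let $f_0\ge0$, and let $w$ solve \eqref{obst} in $\RR^d$ with $\partial_yw\le0$ and $w\sim t|y|$. Put $b=w(\cdot,0)$ and
\[
A(R)=\frac{w(-Re)}R,\qquad D(R)=\int_{\RR^N}\frac{b(x)\,dx}{(R+|x|)^d}\,.
\]
Then $A$ is continuous, nonincreasing and tends to $t$ at infinity. With constants depending only on $N$, we have $A(R)-t\asymp D(R)$, $\ \sup_{B_R}w\le CRA(R)$, and
\begin{equation}\label{energy}
\int_{\{y>0\}}\Big(|\nabla w|^2+\frac{w^2}{(R+|X|)^2}+\sigma_0w\Big)\Psi_R\,dX\le C\,A(R)\,D(R).
\end{equation}
\end{lem}

\begin{proof}
Since $\sigma_0=0$ for $y<0$, formula \eqref{poisson} holds with $\alpha=t$. Hence $A(R)=t+c_N\int b\,(R^2+|\xi|^2)^{-d/2}d\xi$, which gives the assertions on $A$. For $r>0$ let
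\[
u=w-A(r)y^-,\qquad\varepsilon(r)=\int_{\RR^N}\frac{r\,b(\xi)}{(r+|\xi|)^{d+1}}\,d\xi\le D(r)\le CA(r).
\]
We claim that
\begin{equation}\label{L1}
\int_{B_{3r}}|u|\,dX\le Cr^{d+1}\varepsilon(r).
\end{equation}
For $y>0$ we have $0\le u=w\le b(x)$, which takes care of the upper half of the ball. For $y<0$,
\[
u(X)=c_N\int_{\RR^N}b(\xi)\,|y|\,k(X,\xi)\,d\xi,\qquad k=(|x-\xi|^2+y^2)^{-d/2}-(|\xi|^2+r^2)^{-d/2}.
\]
If $|\xi|\le6r$, the integral of $|y||k|$ over the lower half of $B_{3r}$ is at most $Cr$, as we see by estimating the two terms of $k$ separately. If $|\xi|>6r$, then $|k|\le Cr|\xi|^{-d-1}$ in $B_{3r}$. In both cases that integral is at most $Cr^{d+2}(r+|\xi|)^{-d-1}$, and \eqref{L1} follows.

As $w$ is subharmonic, \eqref{L1} gives $\sup_{B_{2r}}w\le CrA(r)$. Therefore $|u|\le CrA(r)$ in $B_{2r}$, and $\int_{B_{2r}}u^2\le Cr^{d+2}A(r)\varepsilon(r)$. Let $\zeta\in C_c^\infty(B_{2r})$ be a standard cutoff, equal to $1$ on $B_r$. The distribution $\Delta y^-$ is Lebesgue measure on $\{y=0\}$, so testing the equation for $u$ with $\zeta u$ yields
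\[
\int\zeta\,(|\nabla u|^2+\sigma_0w)\,dX=A(r)\int_{\RR^N}\zeta(x,0)\,b\,dx+\frac12\int u^2\Delta\zeta\,dX\le Cr^dA(r)\varepsilon(r).
\]
Consequently
\[
r^{-d}\int_{B_r\cap\{y>0\}}\big(|\nabla w|^2+r^{-2}w^2+\sigma_0w\big)\,dX\le CA(r)\varepsilon(r).
\]
We add these inequalities for $r=2^kR$, $k\ge0$. Since $A(2^kR)\le A(R)$ and $\sum_k\varepsilon(2^kR)\le CD(R)$, we obtain \eqref{energy}.
\end{proof}

\begin{lem}[Trace inequality]\label{lem.trace}
Assume \eqref{A+}. There is a function $K(R)$, tending to $0$ as $R\to\infty$, such that for all $R,\Lambda\ge1$ and all Lipschitz $\varphi\ge0$ on $\{y\ge0\}$ with bounded support,
\begin{equation}\label{trace}
\Lambda\int_{\RR^N}\varphi(x,0)\,dx\le C(N,a)\int_{\{y>0\}}\sigma_0\varphi+\Lambda^{3/2}K(R)\Big(\int_{\{y>0\}}\frac{|\nabla\varphi|^2}{\Psi_R}\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $\Lambda=1$. The general case follows by applying this one to $\varphi(x,\Lambda y)$, because $\sigma_0$ and $1/\Psi_R$ are nondecreasing in $y>0$.

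The boxes $W(Q)=Q\times(\ell,2\ell)$ are pairwise disjoint. Let $\varphi_Q$ be the mean of $\varphi$ on $W(Q)$. We first show that
\begin{equation}\label{drained}
|Q|\,\varphi_Q\le C\int_{W(Q)}\sigma_0\varphi+C|W(Q)|^{1/2}\|\nabla\varphi\|_{L^2(W(Q))}\qquad\text{if }\mu^+(Q)\ge a.
\end{equation}
Fix $y\in(\ell,2\ell)$. Let $m$ be the mean of $\varphi(\cdot,y)$ on $Q$, and let $J^2$ be the mean of $\ell^2|\nabla_x\varphi(\cdot,y)|^2$. The function $\eta=\min\{\varphi(\cdot,y),m\}$ satisfies $\eta^2\le m\varphi$, and the mean of $(\eta-m)^2$ is at most $J^2$ by Poincar\'e's inequality. Inserting $\eta$ in \eqref{mu} we get
\[
m^2\le CJ^2+Cm\,\ell^{1-N}\int_{E^+(Q)}\varphi(x,y)\,dx,\qquad\text{so}\qquad m\le CJ+C\ell^{1-N}\int_{E^+(Q)}\varphi(x,y)\,dx.
\]
Since $\sigma_0=1$ on $E^+(Q)\times(\ell,2\ell)$, averaging in $y$ gives \eqref{drained}.

Next, if $Q$ is a unit cube then $|\int_Q\varphi(x,0)\,dx-\varphi_Q|\le\int_{Q\times(0,2)}|\nabla\varphi|$. If $Q$ is any cube and $Q'$ its parent, Poincar\'e's inequality gives
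\[
|Q|\,|\varphi_Q-\varphi_{Q'}|\le C\int_{W(Q)\cup W(Q')}|\nabla\varphi|.
\]
Start from a unit cube and pass to successive parents, stopping at the first cube with $\mu^+\ge a$. This chain is finite by \eqref{A+}, since $\omega$ does not tend to zero along it. A given cube $Q$ belongs to at most $|Q|$ chains. We telescope along each chain, use \eqref{drained} at its end, and add over the unit cubes:
\[
\int_{\RR^N}\varphi(x,0)\,dx\le C\int_{\{y>0\}}\sigma_0\varphi+C\sum_{W\in\mathcal W}|W|^{1/2}\|\nabla\varphi\|_{L^2(W)}.
\]
Here $\mathcal W$ consists of the boxes $Q\times(0,1)$ and $W(Q)$ for unit cubes $Q$, and of the boxes $W(Q')$ for the parents $Q'$ of cubes with $\mu^+<a$. Let $U$ be their union. On each of them $\Psi_R$ is comparable to a constant, so the last sum is at most $C(\int_U\Psi_R)^{1/2}(\int|\nabla\varphi|^2/\Psi_R)^{1/2}$. Since $\int_{W(Q')}\Psi\asymp\omega(Q)$, condition \eqref{A+} gives $\int_U\Psi<\infty$. Hence $K(R)=C(\int_U\Psi_R)^{1/2}\to0$ by dominated convergence.
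\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm.exist}.} We call $v$ an \emph{upper barrier of slope $t$} if it is continuous in $\RR^d$ and
\[
ty^-\le v\le C(1+|X|),\qquad\Delta v\le\sigma_0,\qquad v\sim t|y|.
\]

\step{1}{The approximations} This step holds for any datum. By (F3), $w_n(t)$ is nondecreasing and convex in $t$, vanishes for $t=0$, and lies below every upper barrier of slope $t$. If $f_0\ge0$, then $w_n(t)\ge ty^-$, because $w_n(t)$ is harmonic in $Z_n\cap\{y<0\}$.

Moreover $\partial_yw_n\le0$. Indeed, for $0<h<2n$ the function $v=w_n(t,\cdot-he)$ satisfies $\Delta v\le\sigma_0$ in $Z_n\cap(Z_n+he)$. On the top of this cylinder $w_n=0$, on its bottom $v=tn\ge w_n$, and on its side $v=t(y-h)^-\ge w_n$. So $v\ge w_n$ by (F3).

If an upper barrier of slope $t$ exists, then $w_n(t)$ is precompact in $C^1_\loc$. Any limit $w$ satisfies $0\le\Delta w\le\sigma_0$, with equality on the right in $\{w>0\}$. By (F1) it solves \eqref{obst} in $\RR^d$.

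\step{2}{Condition \eqref{A+} gives upper barriers} Fix $t>0$ and consider the truncated data $f_0^j=\min\{f_0^+,j\}$, with dry indicators $\sigma_0^j$. They have the upper barrier $\int_0^t(j+\tau-y)^+d\tau$. Step 1 provides solutions $w^j\ge ty^-$ of the corresponding problems \eqref{obst}, and Lemma \ref{lem.energy} applies to them. Let $A=A(R)$ and $D=D(R)$ refer to $w^j$.

We use \eqref{trace} with $\varphi=\zeta(X/k)\,w^j\,\Psi_R$, where $\zeta$ is a standard cutoff and $k\ge R$. Then
\[
|\nabla\varphi|^2/\Psi_R\le C\big(|\nabla w^j|^2+(w^j)^2(R+|X|)^{-2}\big)\Psi_R,
\]
and $\sigma_0\le\sigma_0^j$ in $\{y>0\}$. Applying \eqref{energy} and letting $k\to\infty$, we find
\[
\Lambda D\le C_1AD+C_1\Lambda^{3/2}K(R)\sqrt{AD},\qquad C_1=C_1(N,a)\ge1.
\]
Choose $\Lambda=2C_1(t+1)$. If $A(R)=t+1$, then $D(R)\asymp1$, and the inequality forces $K(R)\ge c(N,a,t)>0$. This is false for $R\ge R_0$, where $R_0\ge1$ does not depend on $j$. As $A$ is continuous and tends to $t$, we conclude that $A(R)<t+1$ for all $R\ge R_0$. Thus
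\[
w^j\le C(t+1)(R_0+|X|)\qquad\text{for all }j.
\]
A subsequence of $w^j$ converges locally uniformly to a function $v\ge ty^-$ of linear growth, with $0\le\Delta v\le\one_{\{y>f_0^+\}}\le\sigma_0$. By (F2), $v\ge\alpha y^-$ and $v\sim\alpha|y|$ for some $\alpha\ge t$. Then $(t/\alpha)v$ is an upper barrier of slope $t$ for $f_0$.

\step{3}{Condition \eqref{A-} gives lower bounds} Fix $t>0$. We construct a superharmonic function $V\ge0$ in $H=\{y<0\}$ such that
\begin{equation}\label{lower}
V\sim0\qquad\text{and}\qquad w_n(t)\ge t|y|-V\quad\text{in }Z_n\cap H\text{ for all }n.
\end{equation}
Let $Q$ be a cube and $\bar\mu=\min\{1,\mu^-(Q)\}$. There is $\eta\in H^1(Q)\cap C(\overline Q)$ with
\begin{equation}\label{eta}
\int_Q\big((1-\eta)^2+\ell^2|\nabla\eta|^2\big)+\ell\int_{E^-(Q)}\eta^2\le3\bar\mu\,|Q|.
\end{equation}
If $\mu^-(Q)>1$, take $\eta=0$. Otherwise take the first eigenfunction, normalized to have mean $1$. Poincar\'e's inequality $\int_Q(1-\eta)^2\le\pi^{-2}\ell^2\int_Q|\nabla\eta|^2$ then gives $\int_Q\eta^2\le2|Q|$, and \eqref{eta} follows.

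Put $W^-=\overline Q\times[-2\ell,-\ell]$ and $F_Q=\{\eta\le1/2\}\times[-2\ell,-\ell]$. Up to a null set, the dry points of $W^-$ lie over $E^-(Q)$. So \eqref{eta} gives $\int_{W^-\setminus F_Q}\sigma_0\le12\bar\mu\ell^N$. By reflection and cutoff, $1-\eta(x)$ extends from $W^-$ to a continuous function $\phi$, supported within distance $\ell/2$ of $W^-$, with $\int|\nabla\phi|^2\le C\bar\mu\ell^{N-1}$. The open set $\{\phi>1/4\}$ contains $F_Q$, and its Green capacity in $H$ is at most $C\bar\mu\ell^{N-1}$. Let $\nu_Q$ be its equilibrium measure, whose Green potential equals $1$ on that set, and define
\[
m_Q=2t\ell\,\nu_Q+\sigma_0\one_{W^-\setminus F_Q}\,dX,\qquad m=\one_{\{-1<y<0\}}\,dX+\sum_Qm_Q.
\]
The mass of $m_Q$ is at most $C(1+t)\bar\mu\ell^N$. Hence $\int|y|\Psi\,dm<\infty$ by \eqref{A-}.

Let $V$ be the Green potential of $m$ in $H$. The mean over $B_{R/2}(-Re)$ of the Green function with pole $X$ is at most $CR|y|\Psi_R(X)$. So $V$ is superharmonic, and $V\sim0$ by dominated convergence. On the closed set $F=\bigcup_QF_Q$ we have $V\ge t|y|$, and in $H\setminus F$ we have $-\Delta V\ge\sigma_0$. Therefore $w_n(t)+V-t|y|$ is superharmonic in $(Z_n\cap H)\setminus F$, with nonnegative lower limits on the boundary. The minimum principle proves \eqref{lower}.

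\step{4}{Passage to the limit} By Steps 1 and 2, the functions $w_n$ are locally bounded in $(t,X)$, uniformly in $n$. They are locally equi-Lipschitz, in $X$ by (F1) and in $t$ by convexity. Let $w$ be the limit of a subsequence. Each $w(t)$ solves \eqref{obst} and is nonincreasing in $y$, and $w(t)\sim t|y|$ by Steps 2 and 3. For the function $f$ in \eqref{repr} we have, almost everywhere,
\[
\sigma(t)=\sigma_0\one_{\{w(t)=0\}},\qquad\Delta w(t)=\sigma_0-\sigma(t).
\]
Let $p\ge0$ be the right derivative of $w$ in $t$. Then $\partial_t\sigma+\Delta p=0$. The quotients $(w(t+h)-w(t))/h$ are nonnegative, subharmonic and locally uniformly bounded. By Caccioppoli's inequality, $p\in L^\infty_\loc([0,\infty);H^1_\loc)$. For fixed $X$, the set $\{t:w(t,X)=0\}$ is an interval in whose interior $p=0$, so $p\sigma=0$ a.e. Convexity gives
\[
w(t)/t\le p(t)\le w(t+1)-w(t),
\]
whence $p(t)\sim|y|$. Finally, $\sigma_0-\sigma(t)=\Delta w(t)$ is nonnegative and tends to zero in distributions as $t\to0$. It therefore tends to zero in $L^1_\loc$.

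\step{5}{Finiteness} Let $f_0$ be finite a.e. Clearly $f(t)\ge f_0-t$. As $k\to\infty$, $w(t,x,y+k)$ decreases locally uniformly to a function $w_\infty(x)$ with $\Delta_xw_\infty=\one_{\{f(t)=+\infty\}}$. In particular $\Delta_xw_\infty=1$ on $\{w_\infty>0\}$. If $w_\infty(x_0)>0$, the maximum principle for $w_\infty-|x-x_0|^2/2N$ gives $\sup_{|x-x_0|\le r}w_\infty\ge r^2/2N$ for all $r$. This contradicts the linear growth of the upper barrier. So $w_\infty=0$, and $\{f(t)=+\infty\}$ is a null set.\qed

\section{Initial traces of arbitrary solutions}

In this section and the next, nothing is assumed about the sign or the size of $f$.

\begin{thm}[Existence of initial traces]\label{thm.trace}
Let $f$ be a weak solution on $(0,T)$. There is a set $\cT\subset(0,T)$ of full measure on which $f(t)+t$ and $p(t)$ are nondecreasing in $t$. The solution has a unique initial datum $f_0$. For $t\in\cT$, the function $w(t)=\int_0^tp(\tau)\,d\tau$ solves \eqref{obst} in $\RR^d$, and
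\begin{equation}\label{baiocchi}
w(t)\le t\,p(t),\qquad w(t)\sim t|y|,\qquad\sigma(t)=\sigma_0\one_{\{w(t)=0\}}.
\end{equation}
\end{thm}

The delicate point is the monotonicity of the pressure. It rests on a comparison principle at infinity, which will also give uniqueness.

\subsection{A Phragm\'en--Lindel\"of principle in subgraphs}

Let $\Omega\subset\RR^d$ be any open set with $\Omega-he\subset\Omega$ for all $h>0$. Functions in $H^1_0(\Omega)$ are extended by zero. We use two classes of nonnegative functions in $H^1_\loc(\RR^d)$:
\begin{itemize}
\item $q\in\cS(\Omega)$ if $q$ is subharmonic in $\RR^d$, $q\le C(1+|X|)^3$, and $\zeta q\in H^1_0(\Omega)$ for all $\zeta\in C_c^\infty(\RR^d)$;
\item $v\in\cP(\Omega)$ if $\Delta v\le0$ in $\Omega$.
\end{itemize}
If $q\in\cS(\Omega)$ and $v\in\cP(\Omega)$, then $z=(q-v)^+$ belongs to $\cS(\Omega)$. The boundary and growth conditions hold because $0\le z\le q$. Subharmonicity follows by testing $\Delta(q-v)\ge0$ in $\Omega$ with $\zeta\min\{z/\varepsilon,1\}$, $\zeta\ge0$, and letting $\varepsilon\to0$. We also recall Moser's logarithmic estimate \cite{Mo}:
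\begin{equation}\label{log}
\int\psi^2|\nabla\log(1+v)|^2\le4\int|\nabla\psi|^2\qquad\text{for }v\in\cP(\Omega),\ \psi\in H^1_0(\Omega).
\end{equation}
For $\psi\in C_c^\infty(\Omega)$ it comes from the test function $\psi^2/(1+v)$, and Fatou's lemma gives the general case.

The next lemma carries an inequality down vertical lines, from wherever it holds into the cone in which the asymptotics are known.

\begin{lem}\label{lem.key}
Let $q\in\cS(\Omega)$, $q\not\equiv0$, and let $v_1,v_2\in\cP(\Omega)$ with $v_i\sim\alpha_i|y|$. If $v_1\ge v_2$ a.e.\ on $\{q>0\}$, then $\alpha_1\ge c_0\alpha_2$, where $c_0>0$ depends only on $N$ and $\gamma$.
\end{lem}

\begin{proof}
All constants below depend only on $N$ and $\gamma$. Let $M(R)=\sup_{B_R}q$. By the cubic bound there are arbitrarily large $R$ with $0<M(4R)\le4^4M(R)$. For such $R$ put
\[
g(X)=\zeta(X)\frac{q(RX)}{M(4R)},\qquad\Theta(X)=\log\frac{1+v_1(RX)}{1+v_2(RX)},
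\]
where $\zeta\in C_c^\infty(B_3)$ is a fixed cutoff equal to $1$ on $B_2$. Then $g\in H^1_0(\Omega/R)$, $0\le g\le1$, and $\Theta\ge0$ a.e.\ on $\{g>0\}$. The mean value inequality gives $\int g\ge c$, and Caccioppoli's inequality gives $\int|\nabla g|^2\le C$.

Let $L=4/\gamma$ and
\[
\psi(X)=\int_0^{2L}g(X+he)\,dh.
\]
Since $\Omega$ contains its downward translates, $\psi\in H^1_0(\Omega/R)$. Also $\int|\nabla\psi|^2\le C$. Estimate \eqref{log} is invariant under dilations, so
\begin{equation}\label{logpsi}
\int\psi^2|\partial_y\Theta|^2\,dX\le C.
\end{equation}

The function $m(x)=\int g(x,y)\,dy$ is at most $6$, vanishes for $|x|>3$, and has integral at least $c$. Hence $m\ge c_1$ on a set of measure at least $2c_1$, for some $c_1>0$. By \eqref{logpsi} and Chebyshev's inequality, this set has a subset $S$ with $|S|\ge c_1$ on which $\int\psi^2|\partial_y\Theta|^2dy\le C$.

For a.e.\ $x\in S$, the function $\Theta(x,\cdot)$ is locally absolutely continuous and is nonnegative a.e.\ on $\{g(x,\cdot)>0\}$. The heights $y$ with $g(x,y)>0$ and $\int_y^\infty g(x,\cdot)\ge m(x)/2$ form a set of positive measure. Choose one of them, $y_x\in(-3,3)$, with $\Theta(x,y_x)\ge0$. For $-L-1\le y\le y_x$ we have $y+2L\ge3$, and therefore $\psi(x,y)\ge c_1/2$. The Cauchy--Schwarz inequality on this vertical segment gives $\Theta(x,y)\ge-C_2$ along it. In particular
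\[
1+v_1(RX)\ge\exp(-C_2)\,(1+v_2(RX))\qquad\text{a.e.\ on }S\times(-L-1,-L+1).
\]
This set has measure at least $2c_1$ and lies in $B_{\gamma L}(-Le)$. In that ball $R^{-1}(1+v_i(R\,\cdot))\to\alpha_i|y|$ in measure. Letting $R\to\infty$ we obtain $\alpha_1\ge\exp(-C_2)\,\alpha_2$.
\end{proof}

\begin{prop}\label{prop.PL}
Let $z\in\cS(\Omega)$ and $v\in\cP(\Omega)$, with $z\sim\alpha|y|$ and $v\sim|y|$. Assume that $z$ is harmonic in $\Omega$, or that $z\le Cv$ for some constant $C$. Then $z\le\alpha v$.
\end{prop}

\begin{proof}
If $z$ is harmonic in $\Omega$ and $q=(z-\lambda v)^+\not\equiv0$, then Lemma \ref{lem.key} with $v_1=z$ and $v_2=\lambda v$ gives $\alpha\ge c_0\lambda$. So in both cases there is a least $\kappa\ge0$ with $z\le\kappa v$.

Suppose $\kappa>\alpha$, and let $0<\delta<\kappa$. The function $q=(z-(\kappa-\delta)v)^+$ belongs to $\cS(\Omega)$ and is not identically zero. The functions $v_1=\delta v$ and $v_2=\kappa v-z$ belong to $\cP(\Omega)$, and $v_1\ge v_2$ on $\{q>0\}$. The lemma gives $\delta\ge c_0(\kappa-\alpha)$, which is false for small $\delta$.
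\end{proof}

The last argument is the usual one for the uniqueness of kernel functions in Lipschitz domains, with Lemma \ref{lem.key} in the place of the boundary Harnack inequality.

\subsection{Proof of Theorem \ref{thm.trace}}

Let $\cT$ consist of the times that are Lebesgue points of $t\mapsto(\sigma(t),p(t))\in L^1(B_n)\times H^1(B_n)$ for every $n$, and at which $p\ge0$, $p\sigma=0$ and $p\sim|y|$. All times below are taken in $\cT$. For $t_1<t_2$, the function $w_{t_1,t_2}=\int_{t_1}^{t_2}p\,d\tau$ satisfies
\begin{equation}\label{incr}
\Delta w_{t_1,t_2}=\sigma(t_1)-\sigma(t_2).
\end{equation}

\step{1}{The fluid region expands} By \eqref{incr}, $\Delta w_{t_1,t}\ge0$ a.e.\ on $\{p(t)>0\}$. Test with $\zeta\min\{p(t)/\varepsilon,1\}$, where $0\le\zeta\in C_c^\infty(\RR^d)$, divide by $t-t_1$, and let $t_1\uparrow t$. After dropping a nonnegative term we get
\[
\int\min\{p(t)/\varepsilon,1\}\,\nabla p(t)\cdot\nabla\zeta\,dX\le0.
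\]
Letting $\varepsilon\to0$ shows that $p(t)$ is subharmonic. By \eqref{incr}, $\sigma(t)$ is nonincreasing in $t$, which means that $f(t)+t$ is nondecreasing. Define $f_0$ as its a.e.\ limit along a sequence $t_k\downarrow0$. By monotonicity $\sigma(t)\to\sigma_0$ in $L^1_\loc$ as $t\to0$, and this limit determines $f_0$ a.e.

\step{2}{Properties of the pressure} Let $\Omega_t$ be the largest open set on which $\sigma(t)=0$ a.e. It contains its downward translates and increases with $t$. By Step 1, $w_{t_1,t_2}\,\sigma(t_2)=0$. Since $w_{t_1,t_2}$ is of class $C^1$, the set $\{w_{t_1,t_2}>0\}$ is contained in $\Omega_{t_2}$, and so $\zeta w_{t_1,t_2}\in H^1_0(\Omega_{t_2})$ for all $\zeta\in C^\infty_c(\RR^d)$. By \eqref{incr}, $w_{t_1,t_2}$ is harmonic in $\Omega_{t_1}$.

Now $p(t)$ is the limit in $H^1_\loc$ of its averages in time from either side. The averages from the left give $\zeta p(t)\in H^1_0(\Omega_t)$. Those from the right show that $p(t)$ is harmonic in $\Omega_t$.

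By (F1), $w_{t_1,t_2}$ has at most quadratic growth. Hence $\int p(t)(1+|X|)^{-d-3}dX<\infty$ for a.e.\ $t$, and we remove the other times from $\cT$. The mean value inequality gives $p(t)\le C_t(1+|X|)^3$. We have proved that
\begin{equation}\label{pS}
p(t)\in\cS(\Omega_t)\qquad\text{and}\qquad\Delta p(t)=0\ \text{ in }\Omega_t.
\end{equation}

\step{3}{Integration down to $t=0$} For $t_1<t_2$, Proposition \ref{prop.PL} in $\Omega_{t_1}$, with $z=p(t_1)$ and $v=p(t_2)$, gives $p(t_1)\le p(t_2)$. Therefore $w(t)$ is well defined and
\[
(t-t_1)\,p(t_1)\le w(t)\le t\,p(t)\qquad\text{for all }t_1<t.
\]
It follows that $w(t)\sim t|y|$. Letting $t_1\to0$ we also get $\Delta w(t)=\sigma_0-\sigma(t)$ and $w(t)\sigma(t)=0$. So $\sigma(t)=0$ a.e.\ on $\{w(t)>0\}$, while $\sigma(t)=\sigma_0$ a.e.\ on $\{w(t)=0\}$ by (F1). This proves \eqref{obst} and \eqref{baiocchi}.\qed

\section{Uniqueness without sign or growth conditions}

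\begin{thm}[Comparison and uniqueness]\label{thm.uniq}
Let $f^1,f^2$ be weak solutions on $(0,T)$ whose initial data satisfy $f_0^1\le f_0^2$ a.e. Then $w^1(t)\le w^2(t)$ and $f^1(t)\le f^2(t)$ a.e., for a.e.\ $t$. In particular, a weak solution and its pressure are determined by the initial datum.
\end{thm}

\begin{proof}
Fix a time $t$ that belongs to the set $\cT$ of both solutions, and let $z=(w^1(t)-w^2(t))^+$. On the open set $\{z>0\}$ we have $w^1(t)>0$, so that
\[
\Delta w^1(t)=\sigma_0^1\ge\sigma_0^2\ge\Delta w^2(t).
\]
Hence $z$ is subharmonic in $\RR^d$. By \eqref{baiocchi}, $z\le t\,p^1(t)$ and $z\sim0$. By \eqref{pS}, $z\in\cS(\Omega_t^1)$ and $p^1(t)\in\cP(\Omega_t^1)$. Proposition \ref{prop.PL} with $\alpha=0$ gives $z=0$. The last identity in \eqref{baiocchi} then yields $\sigma^1(t)\ge\sigma^2(t)$, that is, $f^1(t)\le f^2(t)$.
\end{proof}

Comparison with constants and with translates shows that every weak solution keeps the upper bound, the lower bound and any modulus of continuity of its datum. In particular, a solution has one sign if and only if its datum has that sign.

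\section{Optimality of the class of data}

\begin{thm}[Equivalence of data and solutions]\label{thm.opt}
Let $f_0$ be measurable, with $f_0\ge0$ or $f_0\le0$. The following are equivalent:
\begin{enumerate}
\item[(a)] there is a weak solution with datum $f_0$ on some interval $(0,T)$;
\item[(b)] there is exactly one weak solution with datum $f_0$ on $(0,\infty)$;
\item[(c)] $f_0\in\cA$.
\end{enumerate}
In that case \eqref{A+} holds for every $a>0$, and the solution is given by \eqref{repr}.
\end{thm}

Data bounded on one side are covered by adding a constant.

\medskip
\noindent\textit{Proof.} Theorems \ref{thm.exist} and \ref{thm.uniq} show that (c) implies (b), and (b) clearly implies (a). Assume (a). Fix $t\in\cT$ with $t\le1$, and let $w=w(t)$ be as in Theorem \ref{thm.trace}. Constants may now depend on $t$ and $\gamma$.

\step{1}{Nonnegative data} Here $\mu^-=0$, and we must prove \eqref{A+} for a given $a>0$. By (F2), $w\ge ty^-$ and $b=w(\cdot,0)\in L^1_\Phi$. In view of \eqref{count}, it is enough to find $c,\theta>0$ such that
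\begin{equation}\label{big}
|Q\cap\{b\ge c\ell\}|\ge\theta|Q|\qquad\text{whenever }\mu^+(Q)<a.
\end{equation}

Let $0<h\le\ell$, and consider in $Q\times(-h,h)$ the function $z=\big(\tfrac t2(h-y)-w\big)^+$. It vanishes for $y=\pm h$, and $0\le z\le th$. In this box $\Delta w\le\one_{E^+(Q)\times(0,h)}$. Testing with $\eta(x)^2z$, where $\eta\in C_c^\infty(Q)$, we get
\[
\int\eta^2|\nabla z|^2\le2\int\eta^2z\,\Delta w+4\int z^2|\nabla\eta|^2\le2th^2\int_{E^+(Q)}\eta^2\,dx+8t^2h^3\int_Q|\nabla\eta|^2dx.
\]
Moreover $z(x,0)^2\le\frac h2\int_{-h}^h|\partial_yz|^2dy$, and $z(x,0)>th/4$ where $b<th/4$. Hence, by density, for all $\eta\in H^1_0(Q)$,
\begin{equation}\label{small}
\int_{\{b<th/4\}}\eta^2\,dx\le\frac{16h}t\int_{E^+(Q)}\eta^2\,dx+64h^2\int_Q|\nabla\eta|^2dx.
\end{equation}

Suppose $\mu^+(Q)<a$, and let $\eta_0$ be a minimizer in \eqref{mu} with $\int_Q\eta_0^2=|Q|$. By the inequalities of Sobolev and H\"older, there is $\theta=\theta(N,a)>0$ such that $\int_S\eta_0^2\le|Q|/2$ for every $S\subset Q$ with $|S|\le2\theta|Q|$. Take $\zeta\in C_c^\infty(Q)$ with $0\le\zeta\le1$, $|\nabla\zeta|\le C/\ell$ and $|Q\cap\{\zeta<1\}|\le\theta|Q|$. With $\eta=\zeta\eta_0$ and $h=\delta\ell$, the right-hand side of \eqref{small} is at most $C(\delta+\delta^2)|Q|$. This is less than $|Q|/2$ for a small $\delta>0$ independent of $Q$. So the subset of $Q$ where $\zeta<1$ or $b\ge th/4$ carries more than half of $\int_Q\eta_0^2$, and its measure exceeds $2\theta|Q|$. This proves \eqref{big} with $c=t\delta/4$.

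\step{2}{Nonpositive data: two integral bounds} Now $\mu^+(Q)=\ell$, so \eqref{A+} holds for all $a$, and we must prove \eqref{A-}. Comparison with the state of rest gives $w\le t(t-y)^+$. In the half-space where $\varrho:=t-y>0$, put $g=w/\varrho$, so that $0\le g\le t$.

We use the classical device of adding two dimensions. Regard $g$ as a function of $(x,\xi)\in\RR^N\times\RR^3$, with $\varrho=|\xi|$. For $\xi\ne0$ its Laplacian is $\Delta w/\varrho$, and so the Laplacian of $g^2$ is $2|\nabla g|^2+2\sigma_0w/\varrho^2$. The set $\{\xi=0\}$ is polar, hence $g^2$ extends to a bounded subharmonic function in $\RR^{d+2}$. The Riesz measure of such a function integrates $(1+|\cdot|)^{-d}$. In the original variables this says that
\begin{equation}\label{neg1}
\int_{\{\varrho>0\}}\big(\varrho^2|\nabla g|^2+\sigma_0w\big)\Psi\,dX<\infty.
\end{equation}

For $r\ge2$ let $\Pi_r=\{|x|<r,\ 0<\varrho<2r\}$, and let $g_r$ be the mean of $g$ on $B_{\gamma r}(-re)$. We apply Poincar\'e's inequality in $\Pi_r\cap\{\varrho>r/2\}$. We also apply Hardy's inequality $\int u^2d\varrho\le4\int\varrho^2|\partial_\varrho u|^2d\varrho$ to $g-g_r$, multiplied by a cutoff equal to $1$ for $\varrho\le r/2$ and to $0$ for $\varrho\ge r$. Together they give
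\[
\int_{\Pi_r}|g-g_r|^2\le C\int_{\Pi_r}\varrho^2|\nabla g|^2.
\]
Since $w\sim t|y|$, we have $g_r\to t$. Thus $|\Pi_r\cap\{g<t/2\}|\le C\int_{\Pi_r}\varrho^2|\nabla g|^2$ for all large $r$. Multiply by $r^{-d}$, add over large dyadic $r$, and use \eqref{neg1}:
\begin{equation}\label{neg2}
\int_{\{\varrho>0,\ g<t/2\}}\Psi\,dX<\infty.
\end{equation}

\step{3}{Nonpositive data: conclusion} The boxes $W'(Q)=Q\times(-\ell,-\ell/2)$ are pairwise disjoint. In $W'(Q)$ we have $\ell\le2\varrho$ and $\ell g^2\le2tw$, and $\sigma_0=1$ over $E^-(Q)$. We insert $\eta=g(\cdot,y)$ in \eqref{mu} and integrate in $y$:
\[
\mu^-(Q)\int_{W'(Q)}g^2\le C\int_{W'(Q)}\big(\varrho^2|\nabla g|^2+\sigma_0w\big).
\]
Separating the parts of the box where $g\ge t/2$ and $g<t/2$, we obtain
\[
\min\{1,\mu^-(Q)\}\,|W'(Q)|\le C\int_{W'(Q)}\big(\varrho^2|\nabla g|^2+\sigma_0w+\one_{\{g<t/2\}}\big).
\]
On $W'(Q)$ we have $\Psi\asymp\omega(Q)/|W'(Q)|$. Adding over $Q$, we see that \eqref{A-} follows from \eqref{neg1} and \eqref{neg2}.\qed

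\section{Explicit forms of the test. Examples}\label{sec.explicit}

Write $E=E^\pm(Q)$ and $\mu=\mu^\pm(Q)$. We have
\begin{equation}\label{mubounds}
\frac{|E|}{2|Q|}\le\mu\le\ell^{1-N}|E|,\qquad\text{and}\qquad\mu\ge\frac12\min\{1,|E|\}\quad\text{if }N=1.
\end{equation}
The upper bound comes from $\eta=1$. For the first lower bound, let $\bar\eta$ be the mean of $\eta$, and combine $|E|\bar\eta^2\le2\int_E\eta^2+2\int_Q(\eta-\bar\eta)^2$ with Poincar\'e's inequality. For the last one, average $\eta(x)^2\le2\eta(\xi)^2+2\ell\int_Q|\eta'|^2$ over $x\in Q$ and $\xi\in E$.

\begin{prop}\label{prop.explicit}
\begin{enumerate}
\item[(i)] If $N=1$, then $f_0\in\cA$ if and only if
\[
\sum_{Q:\ |E^+(Q)|<1}\omega(Q)+\sum_Q\min\{1,|E^-(Q)|\}\,\omega(Q)<\infty.
\]
\item[(ii)] In every dimension, $\cA$ contains $L^q(\RR^N)$ for $0<q\le\infty$, and all nonnegative functions in $L^1_\Phi$.
\item[(iii)] A Lipschitz function belongs to $\cA$ if and only if it belongs to $L^1_\Phi$.
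\end{enumerate}
\end{prop}

\begin{proof}
(i) The numbers $\mu^+$ depend only on $f_0^+$. By Theorem \ref{thm.opt}, condition \eqref{A+} is therefore independent of $a$. Now use \eqref{mubounds}.

(ii) If $\mu^+(Q)<1/4$, then $f_0\ge\ell$ on half of $Q$. For $f_0\in L^q$ this can happen only for finitely many values of $\ell$. For $f_0\in L^1_\Phi$ we apply \eqref{count}. So \eqref{A+} holds in both cases. For $f_0\in L^q$, the series \eqref{A-} is at most $\sum_\ell|\{f_0<-\ell\}|<\infty$.

(iii) Let $f_0\in L^1_\Phi$ be Lipschitz. If $E^-(Q)\ne\emptyset$, then $f_0^-\ge\ell/2$ on a fixed fraction of $Q$, so \eqref{count} gives \eqref{A-}. Condition \eqref{A+} was proved in (ii). Conversely, let $f_0\in\cA$ be Lipschitz. There is $M$ such that each point $x$ with $|f_0(x)|\ge M$ lies in a cube with $\ell\asymp|f_0(x)|$ on which $|f_0|>\ell$. For such a cube $\mu^+=0$ or $\mu^-\ge1$. Also $\int_Q|f_0|\Phi\le C\omega(Q)$, because $\ell\asymp|f_0|\le C(1+|x|)$ on $Q$. Adding over these cubes gives $f_0\in L^1_\Phi$.
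\end{proof}

\noindent$\bullet$ \textbf{Arbitrary growth.} Suppose $f_0\ge0$ is bounded on some $\mathbb Z^N$-periodic set of positive measure. By \eqref{mubounds}, $\mu^+(Q)\ge c>0$ for all large cubes. So $f_0$ has a unique global solution, whatever its values on the rest of the space.

\medskip
\noindent$\bullet$ \textbf{The exponent $3$.} Let $N=1$ and let $f_0$ be given by \eqref{example}. For dyadic $R$ and $Q\subset\{R\le|x|\le2R\}$ with $\ell\ge4$,
\[
|E^+(Q)|\asymp\ell\,\min\{1,(\ell R^{-\beta})^{1/2}\}.
\]
Thus $|E^+(Q)|<1$ holds when $\ell\le cR^{\beta/3}$ and fails when $\ell\ge CR^{\beta/3}$. For large $R$, these intervals contribute an amount comparable to $\min\{1,R^{\beta/3-1}\}$ to the series in Proposition \ref{prop.explicit}(i). If $\beta<3$, the large intervals with an endpoint at the origin have $|E^+|\ge1$ and do not contribute. Hence there is a global solution if $\beta<3$, and no local solution if $\beta\ge3$.

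\medskip
\noindent$\bullet$ \textbf{Nonexistence inside the linear class.} Let $N=1$ and $f_0=-\sum_{k\ge1}2^k\one_{(2^k,2^k+1)}$. Then $f_0\in L^1_\Phi$. The intervals $Q=(2^k,2^k+2^{k-1})$ have $|E^-(Q)|=1$ and $\omega(Q)=4/49$. So $f_0\notin\cA$, and there is no solution with this datum.

\section{Comments and open problems}\label{sec.comments}

\noindent$\bullet$ \textbf{The hypotheses of the uniqueness theorem.} The condition at great depth cannot be omitted. For each $c>-1$, the pair $f=ct$, $p=(1+c)((1+c)t-y)^+$ solves \eqref{weak} with zero datum. The requirement that the interface be a graph for positive times cannot be omitted either. For $0<t<1$, the pair
\[
\sigma=\one_{\{t<y<1/t\}},\qquad p=(t-y)^++t^{-2}(y-1/t)^+
\]
solves \eqref{weak}, satisfies $p\sim|y|$, and starts from the flat interface. It describes fluid arriving from $y=+\infty$, in the manner of Tychonov's example.

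\medskip
\noindent$\bullet$ \textbf{Data unbounded on both sides.} For such data Theorems \ref{thm.exist}, \ref{thm.trace} and \ref{thm.uniq} hold, but we do not claim that $f_0\in\cA$ is necessary. We expect that elevations and depressions can cancel, as they do in the angular derivative problem of conformal mapping. We also do not know whether a solution that is unbounded on both sides can cease to exist in finite time.

\medskip
\noindent$\bullet$ \textbf{Regularity.} By Theorem \ref{thm.trace}, at almost every time each weak solution is described by the obstacle problem \eqref{obst}. In the interior of the initially dry region this is the classical obstacle problem, so its local regularity theory applies there. We have not studied which unbounded data lead to a smooth interface. For bounded data see \cite{AK}.

\noindent\textbf{Keywords.} One-phase Muskat problem, nonlinear fractional diffusion, Widder theory, initial traces, Wiener test, obstacle problem.

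\medskip
\noindent\textsc{Mathematics Subject Classification.} 35A01, 35A02, 35R11, 35R35, 76D27, 76S05.

\end{document}
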